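\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{open}{Open problem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\D{\mathcal{D}}
\def\G{\mathcal{G}}
\def\1{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\def\step#1{\smallskip\noindent{\em Step #1.\ }}

\title[The contact process on graphs of subexponential growth]
{Local and global survival of the contact process on graphs of subexponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the contact process has no intermediate phase on any vertex-transitive graph of subexponential growth: the thresholds for global and local survival coincide. This follows from a result valid on every transitive graph. Below the threshold for local survival, each vertex is infected for a finite expected total time, and if the process survives then its expected size grows exponentially.
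\end{abstract}

\maketitle

\section{Introduction}

The contact process, introduced by Harris \cite{Harris}, is the basic stochastic model for the spread of an infection on a graph $G=(V,E)$. An infected vertex recovers at rate $1$ and infects each of its neighbours at rate $\lambda$. Let $\xi^o_t$ be the infected set at time $t$ when initially only the vertex $o$ is infected. The process \emph{survives} if, with positive probability, $\xi_t^o\neq\emptyset$ for all $t$. It \emph{survives locally} if, with positive probability, $o\in\xi_t^o$ for arbitrarily large $t$. The corresponding thresholds are
$$\lambda_1:=\inf\{\lambda:\text{survival}\}\ \leq\ \lambda_2:=\inf\{\lambda:\text{local survival}\}.$$
In the \emph{intermediate phase} $\lambda_1<\lambda<\lambda_2$, the infection may persist, but it eventually leaves every finite set. On Euclidean lattices this phase is empty, as a consequence of the work of Bezuidenhout and Grimmett.

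\begin{theorem}[\cite{BG}]\label{thm:BG}
On $\Z^d$ there holds $\lambda_1=\lambda_2$.
\end{theorem}

In contrast, $\lambda_1<\lambda_2$ on regular trees of degree at least three \cite{Pem,Lig96,Stacey}. Among transitive graphs, the intermediate phase is expected to be a feature of the non-amenable ones; see \cite{Lyons,PS} for a discussion of this problem. The proof of Theorem~\ref{thm:BG} is a block construction, in which the infection is steered by means of the reflections of $\Z^d$. A general transitive graph has no such symmetries. Swart \cite{Swart} showed that, on groups of subexponential growth, a surviving process seen from a typical infected site approaches the upper invariant measure, but this does not locate the infection. To our knowledge, the equality $\lambda_1=\lambda_2$ was open for graphs of subexponential growth, and even for those of polynomial growth. We prove it here.

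The deterministic counterpart of the problem is the hair-trigger effect for the Fisher--KPP equation, which Rossi \cite{Rossi} established in all uniformly smooth domains with Neumann boundary condition. His argument has two ingredients. Slow volume growth prevents a bounded mass from being multiplied by a fixed factor at every step \cite[Lemma~5.1]{Rossi}. The symmetry of the operator then converts this global information into a bound for the principal eigenvalue on bounded sets \cite[Theorems~2.7 and~2.9]{Rossi}. The same mechanism identifies local and global growth rates for reversible branching processes \cite{MT}.

One step of our proof parallels this mechanism, with self-duality in the role of self-adjointness. Since the contact process is not linear, no eigenvalue decides local survival. What we obtain first is a polynomial lower bound for the probability of infecting a given vertex at a late time. The second half of the paper shows that, on any transitive graph, such a bound forces local survival once $\lambda$ is slightly increased.

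\section{Main results}

Throughout the paper $G$ is infinite, connected and vertex-transitive, with finite degree $\Delta$ and graph distance $d$. We fix a vertex $o$ and call $v(r)$ the number of vertices in a ball of radius $r$.

\subsection{The two thresholds}

\begin{theorem}\label{thm:main}
If $G$ has subexponential growth, that is, $\log v(r)=o(r)$ as $r\to\infty$, then $\lambda_1=\lambda_2$.
\end{theorem}

This applies to all Cayley graphs of nilpotent groups and of groups of intermediate growth, such as the Grigorchuk group. No structure theory is used, and no rate is required in the growth condition.

\subsection{The Green function}

Theorem~\ref{thm:main} is a consequence of a description of the phase $\lambda<\lambda_2$ in terms of the Green function
$$\G(x,y):=\int_0^\infty\P(y\in\xi_t^x)\,dt.$$

\begin{theorem}\label{thm:sharp}
Let $G$ have arbitrary growth and let $\lambda<\lambda_2$. The following hold:
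\begin{enumerate}
\item[$(i)$] $\G$ is bounded, and $\G(x,y)\to0$ as $d(x,y)\to\infty$;
\item[$(ii)$] if the process survives, with probability $\theta>0$, then there is $S>0$ such that
$$\forall n\in\N,\qquad \P\big(|\xi^o_{nS}|\geq2^n\big)\geq\theta/2.$$
\end{enumerate}
\end{theorem}

Local survival implies $\G(o,o)=\infty$. Hence, on every transitive graph,
$$\lambda_2=\sup\{\lambda:\G(o,o)<\infty\}.$$
On trees much more precise estimates are known, see \cite{Lalley,Lig99}. On non-amenable groups, the exponential growth of $\E|\xi_t^o|$ for a surviving process is due to Swart~\cite{Swart}.

\begin{remark}
The symmetry of the infection rates cannot be dropped. The process on $\Z$ which only infects to the right survives for large $\lambda$, but never locally.
\end{remark}

We do not settle the problem for all amenable graphs.

\begin{open}
Does $\lambda_1=\lambda_2$ hold on amenable transitive graphs of exponential growth?
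\end{open}

\subsection{Outline of the proof}

In Section~\ref{sec:growth} we show that if $\G$ vanishes at infinity, then distant parts of the infection evolve independently, and a surviving population keeps doubling. We also show that if $\G$ does not vanish at infinity, then at a slightly larger $\lambda$ one has $\sup_y\P(o\in\xi^y_T)\geq T^{\beta-1}$, for some $\beta>0$ and arbitrarily large $T$.

In Section~\ref{sec:local} we deduce that there is a vertex $x$ from which, with probability bounded below, the infection spends a time polynomial in $T$ at $o$. It then has to come back to $x$. As no automorphism need exchange $x$ and $o$, duality only gives a probability $T^{-\varepsilon}$ for this. A sharp threshold argument shows that the long stay at $o$ makes up for the loss.

Several tools are borrowed. Inequality \eqref{eq:OSSS} is a continuous-time form of Hutchcroft's volume inequality \cite{Hut}, which rests on \cite{OSSS}, and we integrate it as in \cite{DRT}. Lemma~\ref{lem:influence} combines Talagrand's inequality \cite{Tal} with the rearrangement method of \cite{BKKKL,Keller}. Averaging over translates to make influences small comes from \cite{BKS}. Sharp thresholds were used to upgrade weak connectivity bounds in \cite{EH}, and were applied to a discretised contact process in \cite{vdB}. A discretisation would cost us a logarithm that we cannot afford, and Lemma~\ref{lem:slab} replaces it.

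\section{Basic properties of the graphical construction}\label{sec:basic}

We refer to \cite{Lig99} for the construction recalled here. Fix $\lambda>0$. The letters $c,C$ denote positive constants which, unless otherwise stated, depend only on $\lambda$ and $\Delta$.

For $s\in[0,1]$, under $\P_s$ we are given independent Poisson processes of \emph{marks} on the time line $\R$: \emph{arrows} at rate $\lambda e^s$ on each oriented edge, and \emph{deaths} at rate $e^{-s}$ on each vertex. We write $(y,t)\to(z,t')$ if a path moving forward in time, along arrows and avoiding deaths, joins the two points. We set
$$\xi_t^A:=\{z: A\times\{0\}\to(z,t)\},\qquad p_t(A,B):=\P_s(\xi_t^A\cap B\neq\emptyset).$$
Up to a linear change of time, this is the contact process with parameter $\lambda e^{2s}$. The dependence on $s$ is indicated only when needed.

The set of $y$ such that $(y,0)\to B\times\{t\}$ has the law of $\xi_t^B$. So, if $\tilde\xi$ is an independent copy of $\xi$, we have the \emph{duality} relation
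\begin{equation}\label{eq:dual}
\P\big(\xi^A_a\cap\tilde\xi^B_b\neq\emptyset\big)=p_{a+b}(A,B)=p_{a+b}(B,A).
\end{equation}
The process with parameter $s$, run at speed $t/t'$, has fewer arrows and more deaths than the one with parameter $s'$ provided $|\log(t'/t)|\leq s'-s$. Hence
\begin{equation}\label{eq:speed}
p^{s'}_{t'}(A,B)\geq p^s_t(A,B)\qquad\text{if }\ |\log(t'/t)|\leq s'-s.
\end{equation}

An event is \emph{increasing} if it is preserved by adding arrows and removing deaths. Let $j$ range over oriented edges and vertices, let $\mu_j$ be the rate of the marks on $j$, and let $D_{j,t}F$ be the change of a functional $F$ when a mark is added on $j$ at time $t$. For an increasing event $\mathcal E$ we define
$$\pi_{\mathcal E}(t):=\sum_j\mu_j\,\E|D_{j,t}\1_{\mathcal E}|,\qquad \D(\mathcal E):=\int_\R\pi_{\mathcal E}(t)\,dt.$$
We use the following standard facts, for which we refer to \cite{LP11,LP17,BLM}.

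\smallskip\noindent\emph{Russo's formula.} The function $s\mapsto\P_s(\mathcal E)$ is nondecreasing and
\begin{equation}\label{eq:russo}
\frac{d}{ds}\P_s(\mathcal E)\geq\D(\mathcal E)\quad\text{for a.e.\ }s.
\end{equation}
This follows by varying the rates in a bounded region only, and then exhausting $V\times\R$. All the functions of $s$ that we differentiate are nondecreasing, so lower bounds for their derivatives can be integrated.

\smallskip\noindent\emph{The covariance identity.} If $\mathcal F_t$ is generated by the marks before time $t$, and $F,F'$ are bounded, then
\begin{equation}\label{eq:cov}
\Cov(F,F')=\int_\R\sum_j\mu_j\,\E\big[\E(D_{j,t}F\mid\mathcal F_t)\,\E(D_{j,t}F'\mid\mathcal F_t)\big]\,dt.
\end{equation}
It implies the \emph{Poincar\'e inequality}: if $q$ is the conditional probability of $\mathcal E$ given the marks outside some region, then $\E[q(1-q)]$ is at most the contribution of that region to $\D(\mathcal E)$.

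\smallskip\noindent\emph{Subadditivity of entropy.} Suppose that countably many regions cover all the marks, and let $q_k$ be the conditional probability of an arbitrary event $\mathcal E$ given the marks outside the $k$-th region. Then
\begin{equation}\label{eq:ent}
\P(\mathcal E)\log\frac1{\P(\mathcal E)}\leq\sum_k\E\Big[q_k\log\frac1{q_k}\Big].
\end{equation}
The regions may overlap, since enlarging one increases the corresponding term, by Jensen's inequality.

\smallskip
Finally, we set $H(q):=-q\log q-(1-q)\log(1-q)$ and
$$\kappa(A,B):=\lambda e^s\,\#\{(y,z)\in A\times B: y\sim z\}\,\1_{A\cap B=\emptyset}.$$
This is the rate at which an infected set $A$, disjoint from $B$, enters $B$.

The next lemma controls the entropy of a crossing of a time slab. An unlikely crossing may require many arrows in quick succession, and $\D$ does not fully account for that. We pay for it by allowing more time.

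\begin{lemma}\label{lem:slab}
There are constants $L\geq1$ and $C$ with the following property. Let $A,B,Z\subset V$, with $A$ finite. Let $\mathcal E$ be the event that $A\times\{0\}\to B\times\{1\}$ when the deaths on $Z$ are ignored. Put
$$Q:=\P(\mathcal E),\qquad R:=\P\big(\xi_u^A\cap B\neq\emptyset\text{ for some }u\in[0,L]\big).$$
Then
\begin{enumerate}
\item[$(i)$] $Q\log(e/Q)\leq CR$;
\item[$(ii)$] $H(Q)\leq C\,\D(\mathcal E)+CR\,\1_{A\cap B=\emptyset}$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ The function $\psi(q):=q\log(e/q)$, extended by $1$ for $q\geq1$, is nondecreasing and subadditive. Let $N_i$ be the number of vertices of $A$ at distance $i$ from $B$, and let $b:=e\lambda\Delta$. Counting the time-ordered sequences of arrows, we find
$$Q\leq\sum_{i\geq0}N_i\sum_{l\geq i}\frac{b^l}{l!}\leq\sum_{i\geq0}q_i,\qquad q_i:=e^bN_i\frac{b^i}{i!}.$$
If $N_i\geq1$ then $\log(e/q_i)\leq C2^i$. Thus $\psi(Q)\leq C\sum_iN_i(2b)^i/i!$, and there is an index $i$ for which
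$$N_i\,(4b)^i/i!\geq c\,\psi(Q).$$
Among these $N_i$ vertices, choose at least $N_i(\Delta+1)^{-2i}$ at mutual distance larger than $2i$. Join each of them to $B$ by a geodesic. These geodesics are disjoint. Each one transmits the infection within time $L$ with probability at least $e^{-L}e^{-e\lambda L}(\lambda L)^i/i!$, independently of the others. Fixing $L\geq1$ with $\lambda L\geq4b(\Delta+1)^2$, we obtain $R\geq1-e^{-c\psi(Q)}$. This gives $(i)$, because $\psi\leq1$.

$(ii)$ If $A\cap B=\emptyset$, the term $-Q\log Q$ is controlled by $(i)$. Otherwise $Q\geq1/e$, and the Poincar\'e inequality yields
$$-Q\log Q\leq1-Q\leq eQ(1-Q)\leq e\,\D(\mathcal E).$$
For the other term, apply \eqref{eq:ent} to the complement of $\mathcal E$. We use one region for each vertex $z$, consisting of the deaths at $z$ and the arrows from or to $z$ during $[0,1]$. Let $q_z$ be the corresponding conditional probability. A configuration of this region with no arrow and at least one death is the least favourable one to $\mathcal E$, and such configurations have probability at least $c$. So either $q_z=0$ or $q_z\geq c$. In both cases $-q_z\log q_z\leq Cq_z(1-q_z)$. Since each mark lies in at most two regions, the Poincar\'e inequality gives $-(1-Q)\log(1-Q)\leq C\D(\mathcal E)$.
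\end{proof}

We also need an influence inequality on general product spaces. Its proof is given in the appendix.

\begin{lemma}\label{lem:influence}
Let $(\omega_k)$ be countably many independent random variables with values in standard Borel spaces. Let $f$ be the average of finitely many indicators $\1_{\mathcal E_i}$ of events depending on them. Put $q_{i,k}:=\P(\mathcal E_i\mid\omega_l,\ l\neq k)$ and, writing $\langle\cdot\rangle$ for the average over $i$,
$$\mathcal H:=\sum_k\big\langle\E H(q_{i,k})\big\rangle,\qquad \nu:=\sup_k\big\langle\E\min\{q_{i,k},1-q_{i,k}\}\big\rangle.$$
Then $\Var f\leq C\,\mathcal H/\log(e/\nu)$, with a universal constant $C$.
\end{lemma}

\section{Green function and growth}\label{sec:growth}

We start with the analogue of the growth argument of \cite{Rossi}.

\begin{proposition}\label{pro:growth}
Let $s=0$. Assume that the process survives with probability $\theta>0$, and that $\G(x,y)\to0$ as $d(x,y)\to\infty$. Then the conclusion of Theorem~\ref{thm:sharp}$(ii)$ holds.
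\end{proposition}

\begin{proof}
Consider independent copies of the process started from $x$ and $y$. By \eqref{eq:dual}, the expected time during which they intersect is
$$\int_0^\infty p_{2t}(x,y)\,dt=\tfrac12\G(x,y).$$
Once they share a vertex, they both retain it for a time of mean at least $1/2$. So the probability that they ever intersect is at most $\G(x,y)$.

Choose $k$ so that a binomial variable with parameters $k$ and $\theta/2$ is at least $2$ with probability at least $9/10$. Then choose $r$ so that $k^2\G(x,y)\leq1/10$ whenever $d(x,y)\geq r$. On the event of survival, $|\xi_t^o|\to\infty$ almost surely. Hence there is $S$ such that, with probability at least $9\theta/10$, the set $\xi_S^o$ contains $k$ vertices at mutual distance at least $r$.

The process started from $k$ such vertices can be coupled with $k$ independent copies, one from each vertex, so that it equals their disjoint union until two of them intersect. The probability that this ever happens is at most $1/10$. If $\P(|\xi_t^o|\geq q)\geq\theta/2$, the Markov property therefore gives
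$$\P\big(|\xi^o_{S+t}|\geq2q\big)\geq\frac{9\theta}{10}\Big(\frac9{10}-\frac1{10}\Big)\geq\frac\theta2.$$
We conclude by induction, starting from $t=0$ and $q=1$.
\end{proof}

The next result shows that the hypothesis on $\G$ follows from a decay slightly slower than $1/t$, if the latter holds at a larger parameter.

\begin{proposition}\label{pro:decay}
For any $\eta\in(0,1]$ there is $\beta\in(0,1/2]$ with the following property. If
\begin{equation}\label{eq:decay}
\sup_yp_t^\eta(y,o)\leq t^{\beta-1}\quad\text{for all large }t,
\end{equation}
then, at $s=0$, $\G$ is bounded and $\G(y,o)\to0$ as $d(y,o)\to\infty$.
\end{proposition}

\begin{proof}
For $T\geq1$ and $y\in V$, write $p_t:=p_t(y,o)$ and
$$w(t):=\frac{1+t}T\,e^{-t/T},\qquad\Gamma=\Gamma_T(y):=\int_0^\infty w(t)\,p_t\,dt.$$
Note that $w(t)\leq Cw(t')$ when $|t-t'|\leq L$.

\step1 {\em For a.e.\ $s$ there holds}
\begin{equation}\label{eq:Gamma}
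\int_0^\infty w(t)\,p_t\log\frac1{p_t}\,dt\leq C\,\frac{d\Gamma}{ds}+C\,\Gamma.
\end{equation}
Let $\mathcal E_t:=\{(y,0)\to(o,t)\}$ and $K(a,b):=\E\,\kappa(\xi_a^y,\tilde\xi^o_b)$. By duality, $K(a,b)$ is the contribution of the arrows to $\pi_{\mathcal E_{a+b}}(a)$. Apply \eqref{eq:ent} to $\mathcal E_t$, with the slabs $[k,k+1]$, $0\leq k\leq\lfloor t\rfloor-1$, and the remaining slab $[\lfloor t\rfloor,t]$.

Given the marks outside $[k,k+1]$, the probability of $\mathcal E_t$ is $p_1(\xi^y_k,B)$, where $B$ is independent of $\xi_k^y$ and has the law of $\xi^o_{t-k-1}$. We use Lemma~\ref{lem:slab}$(ii)$, and bound $R$ by integrating the rate $\kappa$ of entrance into $B$. The contribution of this slab is then at most
$$C\int_k^{k+1}\pi_{\mathcal E_t}(a)\,da+C\int_k^{k+L}K(a,t-k-1)\,da.$$
For the remaining slab, the conditional probability is at most $e\,p_1(\xi^y_{\lfloor t\rfloor},o)$. By Lemma~\ref{lem:slab}$(i)$, its contribution is at most $C$ times the probability that $o$ is infected at some time in $[\lfloor t\rfloor,\lfloor t\rfloor+L]$. This is at most $Cp_{t+L}$.

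Multiply by $w(t)$, integrate, and set $b=t-k-1$ in the terms containing $K$. The left-hand side of \eqref{eq:Gamma} is found to be at most
$$C\int_0^\infty w(t)\D(\mathcal E_t)\,dt+C\int_0^\infty\!\!\int_0^\infty w(a+b)K(a,b)\,da\,db+C\,\Gamma.$$
The double integral is at most $\int w(t)\D(\mathcal E_t)\,dt$, so \eqref{eq:Gamma} follows from \eqref{eq:russo}.

\step2 {\em Conclusion.}
Let $T$ be large and $s\leq\eta$. By \eqref{eq:decay}, we have $\Gamma\leq C'T^\beta$ with $C'$ independent of $T$ and $y$, and
$$\log(1/p_t)\geq\tfrac18\log T\qquad\text{for }t\geq T^{1/4}.$$
The times $t\leq T^{1/4}$ contribute at most $2T^{-1/2}$ to $\Gamma$. Thus, whenever $\Gamma\geq4T^{-1/2}$, \eqref{eq:Gamma} gives $d\Gamma/ds\geq c_0\Gamma\log T$, for some $c_0=c_0(\lambda,\Delta)>0$. Integrating over $[0,\eta]$, we infer that at $s=0$,
$$\sup_y\Gamma_T(y)\leq\max\big\{4T^{-1/2},\,C'T^{\beta-c_0\eta}\big\}.$$
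Take $\beta:=\min\{1,c_0\eta\}/2$. Then $\sum_{j\geq0}\sup_y\Gamma_{2^j}(y)<\infty$.

The weights $w$ corresponding to $T=2^j$ sum to at least $c$ at every $t$, whence $\G(y,o)\leq C\sum_j\Gamma_{2^j}(y)$. Each term tends to $0$ as $d(y,o)\to\infty$, and we conclude by dominated convergence.
\end{proof}

\section{From polynomial bounds to local survival}\label{sec:local}

The three propositions of this section hold on any transitive graph. All the values of $s$ that appear are assumed to lie in $[0,1]$. We use the notation
$$X_T^{y,z}:=\int_0^\infty e^{-t/T}\,\1_{z\in\xi^y_t}\,dt\in[0,T],\qquad\rho(x):=\P\big(x\in\xi_t^o\text{ for some }t\geq0\big).$$

\subsection{A long visit}

\begin{proposition}\label{pro:visit}
Let $\eta>0$ and $0<\gamma<\alpha$. There are $c_1,T_0>0$, depending only on these numbers, with the following property. Let $T\geq T_0$, and assume that $\sup_y\E_{s_0}X_T^{y,o}\geq T^\alpha$. Then there is $x\in V$ such that, at the parameter $s_0+\eta$,
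$$\P\big(X_T^{x,o}\geq T^{\alpha-\gamma}\big)\geq c_1,\qquad\rho(x)\geq T^{-4\gamma}.$$
\end{proposition}

\begin{proof}
We drop the index $T$ and set, for real $m>0$,
$$F_m:=\sup_y\P(X^{y,o}\geq m),\qquad S_m:=\int_0^mF_l\,dl,\qquad S:=S_\infty.$$
We have $T^\alpha\leq S\leq T$ for $s\geq s_0$.

\step1 {\em A differential inequality.}
Fix $y$ and $m$. Let $X:=X^{y,o}$, $\mathcal E:=\{X\geq m\}$ and $Y:=1-e^{-X/m}$. Add at time $t\geq0$ either a death at $z$ or an arrow pointing to $z$. This changes $X$ by at most the weighted time $X'$ during which $o$ is infected by $(z,t)$. The variable $X'$ is independent of $\mathcal F_t$ and is stochastically smaller than $X^{z,o}$. Therefore
$$\E\big(|D_{j,t}Y|\ \big|\ \mathcal F_t\big)\leq\sup_z\E\min\{1,X^{z,o}/m\}\leq S_m/m,$$
and \eqref{eq:cov} yields $\Cov(\1_{\mathcal E},Y)\leq\D(\mathcal E)S_m/m$. On the other hand, $Y\geq1/2$ on $\mathcal E$ and $\E Y\leq S_m/m$, so the covariance is at least $\P(\mathcal E)(1/2-S_m/m)$. Hence
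$$\frac d{ds}\P(\mathcal E)\geq\Big(\frac m{2S_m}-1\Big)\P(\mathcal E).$$
Integrating and taking the supremum over $y$, we obtain
\begin{equation}\label{eq:OSSS}
\frac{d}{ds}\big(e^sF_m\big)\geq\frac m{2S_m}\,e^sF_m\quad\text{for a.e.\ }s.
\end{equation}

\step2 {\em Choice of the scales.}
Split $[s_0,s_0+\eta]$ into $\lceil1/\gamma\rceil$ intervals of equal length $2\delta$. Since $1\leq S\leq T$, one of them, say $[\sigma,\sigma+2\delta]$, satisfies $S(\sigma+2\delta)\leq T^\gamma S(\sigma)$. Put
$$n:=T^{-\gamma}S(\sigma)\geq T^{\alpha-\gamma},\qquad N:=T^{2\gamma}S(\sigma).$$
Integrating \eqref{eq:OSSS} over $[\sigma+\delta,\sigma+2\delta]$ gives
$$F_m(\sigma+\delta)\leq e\,\exp\Big(-\frac{\delta m}{2T^\gamma S(\sigma)}\Big).$$
Consequently, for $T$ large,
\begin{equation}\label{eq:tail}
\int_N^\infty F_m\,dm\leq1\qquad\text{for all }s\leq\sigma+\delta.
\end{equation}
In particular $S_N\geq S(\sigma)/2$ on $[\sigma,\sigma+\delta]$, whereas $S_n\leq n$.

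\step3 {\em Conclusion.}
Let $W:=\int_n^NF_m\,dm/m$. By \eqref{eq:OSSS}, on $[\sigma,\sigma+\delta]$,
$$\frac d{ds}\big(e^sW\big)\geq\frac12\int_n^N\frac{F_m}{S_m}\,dm=\frac12\log\frac{S_N}{S_n}\geq\frac\gamma4\log T$$
for $T$ large. Since $W\leq3\gamma F_n\log T$, we get $F_n(\sigma+\delta)\geq\delta/(12e)$. So, at $s=\sigma+\delta$, there is $x$ with
$$\P(X^{x,o}\geq n)\geq c_1:=\delta/(24e).$$
By duality, $\E X^{o,x}=\E X^{x,o}\geq c_1n$. By transitivity and \eqref{eq:tail}, $\E X^{o,x}\leq N\rho(x)+1$. Thus
$$\rho(x)\geq(c_1n-1)/N\geq T^{-4\gamma}$$
for $T$ large. Both bounds persist when $s$ is increased to $s_0+\eta$.
\end{proof}

\subsection{The way back}

Fix $x\in V$ and consider the backward process
$$\zeta_t:=\{y: (y,t)\to(x,t')\text{ for some }t'\geq t\}.$$
It is stationary in $t$, it always contains $x$, and $(\zeta_u)_{u\geq t}$ is independent of $\mathcal F_t$. For $a\leq b$ we define
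$$\mathcal E_{a,b}:=\{o\in\zeta_t\text{ for some }t\in[a,b]\},\qquad U(\ell):=\P(\mathcal E_{0,\ell}).$$
Then $U$ is nondecreasing and subadditive, and $U(0)=\rho(x)$.

\begin{proposition}\label{pro:back}
There is $c_2=c_2(\lambda,\Delta)>0$ such that, for all $x\in V$, $\eta>0$ and integers $m\geq2$,
$$U^{s+\eta}(4m)\geq\min\Big\{\frac14,\ \frac23\,m^{c_2\eta}\rho^s(x)\Big\}.$$
\end{proposition}

\begin{proof}
We may assume that $x\neq o$. For $k\in\Z$, let $\omega_k$ be the collection of marks in the slab $[k,k+1)$. For integers $a<b$, let $q_k^{a,b}$ be the probability of $\mathcal E_{a,b}$ given the other slabs. We call \emph{sources} the points of $\{o\}\times[a,b]$.

\step1 {\em There holds}
\begin{equation}\label{eq:sumH}
\sum_k\E H(q^{a,b}_k)\leq C\,\D(\mathcal E_{a,b})+C\,\D(\mathcal E_{a,b-1}).
\end{equation}
Only the slabs with $k\geq a$ matter. Let $A_k$ be the set of vertices infected by the sources at time $k$. Let $\mathcal N_k$ be the event that the sources have not infected $x$ by time $k$. Let $\mathcal O_k$ be the event that $o\notin\zeta_t$ for all $t\in[k+1,b]$, which is certain if $k\geq b$.

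Outside $\mathcal N_k\cap\mathcal O_k$ we have $q_k^{a,b}=1$. On $\mathcal N_k\cap\mathcal O_k$, the event $\mathcal E_{a,b}$ is the slab crossing of Lemma~\ref{lem:slab}, with $A=A_k$, $B=\zeta_{k+1}$, and
$$Z=\{o,x\}\ \text{ if }k\leq b-1,\qquad Z=\{x\}\ \text{ if }k\geq b.$$
Part $(ii)$ of that lemma gives
$$\E H(q_k^{a,b})\leq C\int_k^{k+1}\pi_{\mathcal E_{a,b}}(t)\,dt+C\,\E\big[R\,\1_{A_k\cap\zeta_{k+1}=\emptyset}\,\1_{\mathcal N_k\cap\mathcal O_k}\big].$$

To estimate the last expectation, put $b':=b-1$ if $k\leq b-1$, and $b':=b$ otherwise. Let $A'_t$ be the set infected at time $t$ by $\{o\}\times[a,b']$, so that $A'_k=A_k$. We may replace $(\zeta_{k+1+u})_{u\geq0}$ by a copy $(\zeta^*_u)_{u\geq0}$ which is independent of all the marks. The event $\mathcal O_k$ then becomes
$$\mathcal O^*:=\{o\notin\zeta^*_u\text{ for all }u\in[0,b-k-1]\}.$$
Now $R$ is at most the conditional probability that $A'_t$ meets $\zeta_0^*$ at some time $t\in[k,k+L]$. The first meeting occurs through an arrow, and $x$ is not infected before it, because $x\in\zeta_0^*$. So the expectation is at most
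$$\int_k^{k+L}\E\big[\kappa(A'_t,\zeta^*_0)\,\1_{\{x\notin A'_u\text{ for all }u\leq t\}}\,\1_{\mathcal O^*}\big]\,dt.$$
By stationarity we may replace, in the integrand, $(\zeta^*_u)_{u\geq0}$ by $(\zeta_{t+u})_{u\geq0}$. Since $b'-t\leq b-k-1$ when $k\leq b-1$, the event $\mathcal O^*$ then implies that no point of $\{o\}\times(t,b']$ leads to $x$. When $k\geq b$ there is no such point. Hence every arrow counted by the integrand turns $\mathcal E_{a,b'}$ from false to true, and the integrand is at most $\pi_{\mathcal E_{a,b'}}(t)$. Summing over $k$ gives \eqref{eq:sumH}.

\step2 {\em Averaging.}
Let $f$ be the average of the indicators of $\mathcal E_{a,b}$ over the $m^2$ pairs of integers with $-2m<a\leq-m$ and $m<b\leq2m$. Put
$$\Psi:=\frac1m\sum_{\ell=2m}^{4m}U(\ell),\qquad\bar\D:=\frac1m\sum_{\ell=2m}^{4m}\D(\mathcal E_{0,\ell}).$$
Then $2\rho(x)\leq\Psi\leq3U(4m)$, and $d\Psi/ds\geq\bar\D$ by \eqref{eq:russo}.

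We apply Lemma~\ref{lem:influence} to $f$. Each length $b-a$ occurs for at most $m$ pairs, so \eqref{eq:sumH} gives $\mathcal H\leq C\bar\D$. By the Poincar\'e inequality,
$$\E\min\{q_k^{a,b},1-q_k^{a,b}\}\leq2\int_k^{k+1}\pi_{\mathcal E_{a,b}}(t)\,dt=2\int_{k-a}^{k-a+1}\pi_{\mathcal E_{0,b-a}}(t)\,dt.$$
For fixed $k$ and fixed length $b-a$, the last intervals of integration do not overlap. It follows that $\nu\leq2\bar\D/m$. Therefore
\begin{equation}\label{eq:dich}
\text{either}\quad\bar\D\geq\sqrt m\quad\text{or}\quad\bar\D\geq c\,(\log m)\Var f.
\end{equation}

The function $f$ lies between the indicators of $\mathcal E_{-m,m}$ and $\mathcal E_{-2m,2m}$. As long as $U(4m)\leq1/4$, we thus have
$$\Var f\geq U(2m)-U(4m)^2\geq U(4m)/4\geq\Psi/12.$$
In both cases of \eqref{eq:dich} we then find $d\Psi/ds\geq c_2\Psi\log m$. The result follows by integration.
\end{proof}

\subsection{Joining the two parts}

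The times at which $o$ is infected are random, and they need not contain any long interval. We now show that they can nevertheless play the role of the interval $[0,\ell]$ in the definition of $U$.

\begin{proposition}\label{pro:glue}
Let $x\in V$ and $\ell,n,\eta,c_1>0$. Assume that, at the parameter $s$, we have $U(\ell)\geq1/4$, and that with probability at least $c_1$ the process $\xi^x$ infects $o$ for a total time at least $n$. Then
$$\P_{s+\eta}\big(x\in\xi_t^x\text{ for some }t\geq n/2\big)\geq\frac18\Big(c_1-\frac{16\,\ell}{\eta n}\Big).$$
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the event in the statement. By \eqref{eq:russo}, there is a parameter in $[s,s+\eta]$ at which $\D(\mathcal E)\leq1/\eta$. The hypotheses still hold at this parameter, and it suffices to prove the bound there. For a finite set $A$, let
$$h(A):=\P(A\cap\zeta_0\neq\emptyset),\qquad\varphi(A):=\delta\,\P(|A\cap\zeta_0|=1),$$
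where $\delta$ is the current death rate. Thus $h(A)$ is the probability that $\xi^A$ ever infects $x$.

Let $o\in A$, and suppose that $\mathcal E_{0,\ell}$ occurs while $A\cap\zeta_0=\emptyset$. As $t$ increases, a vertex can enter $\zeta_t$ only at one of its death marks. So there is a death mark in $A\times(0,\ell]$ just after which $A\cap\zeta_t$ consists of the marked vertex alone. By stationarity, the expected number of such marks is $\ell\varphi(A)$. Hence
\begin{equation}\label{eq:flux}
\frac14\leq U(\ell)\leq h(A)+\ell\,\varphi(A)\qquad\text{whenever }o\in A.
\end{equation}

Define the stopping time
$$\tau:=\inf\{t\geq n/2: h(\xi_t^x)\geq1/8\}.$$
The vertex $x$ is not infected during $[n/2,\tau)$, because $h(A)=1$ when $x\in A$. So, if $t\in(n/2,\tau)$ and $\xi_t^x\cap\zeta_t=\{z\}$, then $\mathcal E$ occurs, and adding a death at $(z,t)$ destroys it. Since $\zeta_t$ is independent of $\mathcal F_t$, this shows that
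$$\E\int_{n/2}^\tau\varphi(\xi_t^x)\,dt\leq\D(\mathcal E)\leq\frac1\eta.$$
By \eqref{eq:flux}, the integrand is at least $1/(8\ell)$ whenever $o\in\xi^x_t$. If $\tau=\infty$ and $o$ is infected for a total time at least $n$, the integral is therefore at least $n/(16\ell)$. Markov's inequality yields
$$\P(\tau<\infty)\geq c_1-\frac{16\,\ell}{\eta n}.$$
Finally, $\P(\mathcal E)\geq\P(\tau<\infty)/8$ by the strong Markov property.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Statement $(ii)$ follows from $(i)$ and Proposition~\ref{pro:growth}. To prove $(i)$, choose $\eta\in(0,1/5]$ with $\lambda e^{10\eta}<\lambda_2$, and let $\beta$ be given by Proposition~\ref{pro:decay}. By that proposition and transitivity, it suffices to verify \eqref{eq:decay}.

Assume by contradiction that, for arbitrarily large $T$, there is $y$ with $p^\eta_T(y,o)>T^{\beta-1}$. In what follows $T$ is large and ranges over these values. Fix $\gamma>0$ such that
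$$\gamma<\beta/4,\qquad4\gamma<c_2\eta\beta/8.$$

By \eqref{eq:speed}, we have $p_t^{2\eta}(y,o)\geq T^{\beta-1}$ for all $t\in[T,e^\eta T]$. Hence $\E_{2\eta}X_T^{y,o}\geq T^{\beta/2}$. Proposition~\ref{pro:visit} provides a vertex $x$ and a constant $c_1>0$, independent of $T$, such that at the parameter $3\eta$,
$$\P\big(X_T^{x,o}\geq T^{\beta/4}\big)\geq c_1,\qquad\rho(x)\geq T^{-4\gamma}.$$
Proposition~\ref{pro:back}, with $m:=\lfloor T^{\beta/8}\rfloor$, then gives $U^{4\eta}(4m)\geq1/4$. We can now apply Proposition~\ref{pro:glue} with $\ell=4m$ and $n=T^{\beta/4}$. Since $\ell/n\to0$, we obtain, using transitivity,
$$\P_{5\eta}\big(o\in\xi_t^o\text{ for some }t\geq T^{\beta/4}/2\big)\geq c_1/16.$$
Letting $T\to\infty$ shows that the process survives locally at $s=5\eta$, that is, with infection parameter $\lambda e^{10\eta}<\lambda_2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
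Suppose that there is $\lambda\in(\lambda_1,\lambda_2)$. By Theorem~\ref{thm:sharp}$(ii)$, we have $|\xi^o_{nS}|\geq2^n$ with probability at least $\theta/2$, for every $n$. On the other hand, the probability that $\xi_t^o$ contains a vertex at distance at least $r$ from $o$ is at most $(\lambda\Delta t)^r/r!$. Taking $t=nS$ and $r=Mn$, for a large integer $M$, this tends to $0$ as $n\to\infty$. Therefore $v(Mn)\geq2^n$ for all large $n$, which contradicts subexponential growth.
\end{proof}

\appendix

\section{The influence inequality}

\begin{proof}[Proof of Lemma~\ref{lem:influence}]
We may assume that the $\omega_k$ are uniform on $[0,1)$. Let $\phi$ be either $H$ or $\phi_0(q):=\min\{q,1-q\}$. For a function $g$ with values in $[0,1]$, define
$$I_k^\phi(g):=\E\int_0^1\phi\big(\P_k(g>t)\big)\,dt,$$
where $\P_k$ denotes probability with respect to $\omega_k$ alone.

Let $Y$ be a $[0,1]$-valued random variable with nonincreasing rearrangement $Y^*$. Then
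$$\int_0^1\phi(\P(Y>t))\,dt=\int_0^1Y^*(u)\,\phi'(u)\,du.$$
As $\phi'$ is nonincreasing, the right-hand side is the supremum of $\E[Y\phi'(\mathsf u)]$ over the uniform random variables $\mathsf u$. Thus $I_k^\phi$ is convex, and
\begin{equation}\label{eq:Ik}
\sum_kI_k^H(f)\leq\mathcal H,\qquad\sup_kI_k^{\phi_0}(f)\leq\nu.
\end{equation}

Let $f_n$ be the conditional expectation of $f$ given the first $n$ binary digits of the first $n$ coordinates. It is an average of compositions of $f$ with measure-preserving bijections acting on each coordinate separately. By convexity it also satisfies \eqref{eq:Ik}, and $\Var f_n\to\Var f$. So it is enough to consider a function on $\{0,\dots,2^n-1\}^n$ satisfying \eqref{eq:Ik}.

Sort such a function in increasing order along the $i$-th coordinate. This preserves its law and $I_i^\phi$. For $k\neq i$, a level set in an $(i,k)$-plane is a $0$--$1$ matrix, and sorting pushes the ones in each row to the same side. The new column sums majorise the old ones, so $I_k^\phi$ does not increase, by the concavity of $\phi$. After sorting along all coordinates in turn, we obtain a function $g$ which is nondecreasing in each of them, satisfies \eqref{eq:Ik}, and has the same variance.

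We regard $g$ as a function of $n^2$ independent fair bits. Let $D_{k,j}g$ be its change when the $j$-th most significant digit of the $k$-th coordinate is flipped, and let $x_{k,j}:=\E|D_{k,j}g|$. On a line in the $k$-th direction, a level set of $g$ is a terminal interval, say of measure $q$. The flip changes membership in it with probability at most $2\min\{q,1-q,2^{-j}\}$. These bounds sum over $j$ to at most $CH(q)$. Hence
$$x_{k,j}\leq2\nu,\qquad\sum_{k,j}x_{k,j}\leq C\mathcal H.$$

Talagrand's inequality \cite[Theorem~1.5]{Tal} states that
$$\Var g\leq C\sum_{k,j}\frac{\|D_{k,j}g\|_2^2}{\log\big(e\|D_{k,j}g\|_2/\|D_{k,j}g\|_1\big)}.$$
Here $\|D_{k,j}g\|_2^2\leq x_{k,j}$. Distinguishing whether or not $\|D_{k,j}g\|_2\geq x_{k,j}^{3/4}$, we see that each term is at most $Cx_{k,j}/\log(e/x_{k,j})$. Since $x_{k,j}\leq2\nu\leq1$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}

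\bibitem{BKS} I.~Benjamini, G.~Kalai, O.~Schramm, First passage percolation has sublinear distance variance, \emph{Ann. Probab.} 31 (2003), 1970--1978.

\bibitem{vdB} J.~van den Berg, Sharpness of the percolation transition in the two-dimensional contact process, \emph{Ann. Appl. Probab.} 21 (2011), 374--395.

\bibitem{BG} C.~Bezuidenhout, G.~Grimmett, The critical contact process dies out, \emph{Ann. Probab.} 18 (1990), 1462--1482.

\bibitem{BLM} S.~Boucheron, G.~Lugosi, P.~Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.

\bibitem{BKKKL} J.~Bourgain, J.~Kahn, G.~Kalai, Y.~Katznelson, N.~Linial, The influence of variables in product spaces, \emph{Israel J. Math.} 77 (1992), 55--64.

\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi, V.~Tassion, Sharp phase transition for random-cluster and Potts models via decision trees, \emph{Ann. of Math.} 189 (2019), 75--99.

\bibitem{EH} P.~Easo, T.~Hutchcroft, The critical percolation probability is local, arXiv:2310.10983.

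\bibitem{Harris} T.~E.~Harris, Contact interactions on a lattice, \emph{Ann. Probab.} 2 (1974), 969--988.

\bibitem{Hut} T.~Hutchcroft, New critical exponent inequalities for percolation and the random cluster model, \emph{Probab. Math. Phys.} 1 (2020), 147--165.

\bibitem{Keller} N.~Keller, On the influences of variables on Boolean functions in product spaces, \emph{Combin. Probab. Comput.} 20 (2011), 83--102.

\bibitem{Lalley} S.~P.~Lalley, Growth profile and invariant measures for the weakly supercritical contact process on a homogeneous tree, \emph{Ann. Probab.} 27 (1999), 206--225.

\bibitem{LP11} G.~Last, M.~D.~Penrose, Poisson process Fock space representation, chaos expansion and covariance inequalities, \emph{Probab. Theory Related Fields} 150 (2011), 663--690.

\bibitem{LP17} G.~Last, M.~D.~Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.

\bibitem{Lig96} T.~M.~Liggett, Multiple transition points for the contact process on the binary tree, \emph{Ann. Probab.} 24 (1996), 1675--1710.

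\bibitem{Lig99} T.~M.~Liggett, \emph{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}, Springer, 1999.

\bibitem{Lyons} R.~Lyons, Phase transitions on nonamenable graphs, \emph{J. Math. Phys.} 41 (2000), 1099--1126.

\bibitem{MT} P.~Maillard, O.~Tough, Generalised principal eigenvalues and global survival of branching Markov processes, arXiv:2505.12127.

\bibitem{OSSS} R.~O'Donnell, M.~Saks, O.~Schramm, R.~Servedio, Every decision tree has an influential variable, \emph{Proc. 46th IEEE FOCS} (2005), 31--39.

\bibitem{Pem} R.~Pemantle, The contact process on trees, \emph{Ann. Probab.} 20 (1992), 2089--2116.

\bibitem{PS} R.~Pemantle, A.~M.~Stacey, The branching random walk and contact process on Galton--Watson and nonhomogeneous trees, \emph{Ann. Probab.} 29 (2001), 1563--1590.

\bibitem{Rossi} L.~Rossi, Stability analysis for semilinear parabolic problems in general unbounded domains, \emph{J. Funct. Anal.} 279 (2020), 108657.

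\bibitem{Stacey} A.~M.~Stacey, The existence of an intermediate phase for the contact process on trees, \emph{Ann. Probab.} 24 (1996), 1711--1726.

\bibitem{Swart} J.~M.~Swart, The contact process seen from a typical infected site, \emph{J. Theoret. Probab.} 22 (2009), 711--740.

\bibitem{Tal} M.~Talagrand, On Russo's approximate zero-one law, \emph{Ann. Probab.} 22 (1994), 1576--1587.

\end{thebibliography}

\end{document}
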